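\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\X{{\mathcal X}}
\def\Av{{\mathcal A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Automatic convergence at a single cusp}
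\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a symmetric formal Fourier--Jacobi series given at a single cusp converges to a modular form. This holds for every level, weight and cogenus, and for every $\Q$-simple group of Hermitian type and rational rank at least two. It follows from a sharp criterion: a collection of Fourier--Jacobi expansions forces convergence exactly when the centers of the corresponding unipotent radicals have trivial intersection. As an application, we compute Pollack's spaces of formal modular forms for an arbitrary domain, which answers a question of his.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A formal Fourier series with enough of the symmetries of a holomorphic modular form is forced to converge. Pollack \cite{Pol26} proved such an \emph{automatic convergence} theorem for a class of tube domains, assuming that the series is given at all cusps, and asked what happens when it is given at fewer. We show that one cusp is enough, on tube and non-tube domains alike, and we determine which collections of Fourier--Jacobi expansions force convergence.

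\subsection{Holomorphic automorphic forms}
Let $G$ be a connected semisimple $\Q$-simple group of $\Q$-rank $s\geq2$ whose symmetric space $D$ is Hermitian. Arithmetic subgroups are taken inside $G(\R)^0$. A \emph{weight} is a $G(\C)$-equivariant holomorphic vector bundle $\E$ on the compact dual $\check D\supseteq D$. We fix a $G(\R)^0$-invariant Hermitian norm $\|\cdot\|$ on $\E|_D$. For an arithmetic group $\Gamma$, let $M_\E(\Gamma)$ be the space of $\Gamma$-invariant holomorphic sections of $\E$ over $D$. By the Koecher principle no condition at the cusps is needed.

Let $F$ be a proper rational boundary component of $D$, with normalizer $Q_F$. Let $N_F$ be the group of real points of the unipotent radical of $Q_F$, and let $Z_F$ be the center of $N_F$. This is a real vector space with a rational structure and a distinguished open cone $C_F$. We write $n(z)\in G(\C)$ for the element given by $z\in Z_F\otimes\C$, and we set $D_F=n(Z_F\otimes\C)D\subseteq\check D$. A holomorphic section $\phi$ of $\E$ over $D_F$ has \emph{index} $m\in Z_F^\vee$ if
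\[
\phi(n(z)p)=e^{2\pi i m(z)}\,n(z)\phi(p)\qquad(z\in Z_F\otimes\C,\ p\in D_F).
\]

Write $F_0\leq F$ if $F_0$ lies in the closure of $F$; then $Z_F\subseteq Z_{F_0}$. We count $D$ as an improper boundary component, with $Z_D=0$. If $F_0<F<D$, let $G_F$ be the connected Hermitian factor of a rational Levi subgroup of $Q_F(\R)$, and let $H_F=N_FG_F$ be the \emph{Jacobi group}. For example, if $G=\Sp_{2n}$, then $F$ corresponds to an isotropic subspace $E$, and $Z_F=\Sym^2E$ and $G_F=\Sp(E^\perp/E)$. The dimension of $E$ is called the cogenus.

\begin{definition}
Let $\Lambda$ be an arithmetic subgroup of $H_F$. A \emph{Jacobi form} of weight $\E$, index $m$ and level $\Lambda$ is a $\Lambda$-invariant holomorphic section $\phi$ of $\E$ over $D_F$, of index $m$, such that $g\mapsto\|\phi(gp)\|$ has moderate growth on $H_F$ for each $p\in D$.
\end{definition}

\subsection{Formal modular forms}
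Fix a rational boundary component $F_0<D$, the cusp at which we expand. Put $J=Z_{F_0}$ and $C=C_{F_0}$. For $T\in J^\vee$ we write $T\geq0$ if $T$ is nonnegative on $C$.

\begin{definition}
A \emph{formal series} of weight $\E$ at $F_0$ is a formal sum $f=\sum_T a_T$. Here $T$ runs over the elements $T\geq 0$ of a lattice in $J^\vee(\Q)$, and $a_T$ is a holomorphic section of $\E$ over $D_{F_0}$ of index $T$. For $F>F_0$ and $m\in Z_F^\vee$, set
\[
f_{F,m}=\sum_{T|_{Z_F}=m}a_T.
\]
If $F<D$, we say that $f$ has \emph{Jacobi type along $F$}, of level $\Lambda$, if every $f_{F,m}$ converges on $D$ to a Jacobi form of level $\Lambda$.
\end{definition}

Convergence always means absolute and locally uniform convergence on $D$. When $D$ is the tube domain over $C$, the term $a_T$ is a constant vector times $q^T$. The group $Q_{F_0}(\Q)\cap G(\R)^0$ acts termwise on formal series.

Our main theorem assumes no invariance under this group.

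\begin{theorem}\label{thm:main}
Let $F_1,\dots,F_\ell$ be rational boundary components with $F_0<F_j<D$. Let $F_*\leq D$ be the rational boundary component with $Z_{F_*}=\bigcap_{j=1}^{\ell}Z_{F_j}$.
\begin{enumerate}
\item If a formal series $f$ at $F_0$ has Jacobi type along $F_1,\dots,F_\ell$, then $f_{F_*,m}$ converges for every $m\in Z_{F_*}^\vee$.
\item If $F_*=D$, every such $f$ converges to a modular form. More precisely, shrink the levels $\Lambda_1,\dots,\Lambda_\ell$ so that they lie in one arithmetic group $\Gamma$. Then they generate a subgroup $\Delta$ of finite index in $\Gamma$, and $f\in M_\E(\Delta)$.
\item If $F_*\neq D$, then in a suitable weight there is a divergent formal series at $F_0$ that has Jacobi type along $F_1,\dots,F_\ell$.
\end{enumerate}
\end{theorem}

For $\Sp_{2n}$, the condition $F_*=D$ says that the isotropic subspaces $E_1,\dots,E_\ell$ have zero intersection. In particular, any two distinct expansions of cogenus one suffice. In the presence of the usual symmetries, one expansion suffices.

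\begin{corollary}\label{cor:onecusp}
Let $\Gamma$ be any arithmetic subgroup of $G$, and let $F_0<F<D$. The group $\Delta$ generated by $\Gamma\cap Q_{F_0}$ and $\Gamma\cap H_F$ has finite index in $\Gamma$. Every $(\Gamma\cap Q_{F_0})$-invariant formal series at $F_0$ that has Jacobi type along $F$, of level $\Gamma\cap H_F$, converges to an element of $M_\E(\Delta)$.
\end{corollary}

We now turn to the adelic setting of \cite{Pol26}. There $D$ is the tube domain of a rational Jordan algebra $J$ of rank at least two, and $G$ is of symplectic, unitary, quaternion unitary, orthogonal or $E_7$ type, with $G(\R)$ connected. The Siegel parabolic is $P=M_PN_P=Q_{F_0}$. The parabolic $Q=Q_F$ is the stabilizer of a highest root line $Z_F=\R e$, and $Q'$ is the centralizer of $Z_F$. The weight comes from an algebraic representation $(\rho,V_\rho)$ of $M_P(\C)$. Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(t)=e^{2\pi it}$.

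Let $U\subseteq G(\A_f)$ be a compact open subgroup, and let $X\subseteq G(\A_f)$ be nonempty with $XU=X$. Following \cite[Definition 1.3]{Pol26}, the space $M^f_\rho(X,U)$ of \emph{formal modular forms} consists of the families of right $U$-invariant functions $a_T:X\to V_\rho$, for $T\in J^\vee(\Q)$, that vanish unless $T\geq0$ and satisfy two conditions.
\begin{itemize}
\item[(P)] If $v\in J(\A_f)$, $\gamma\in M_P(\Q)$, and both $x$ and $n(v)\gamma x$ lie in $X$, then
\[a_T(n(v)\gamma x)=\psi((T,v))\rho(\gamma)a_{T\cdot\gamma}(x).\]
\item[(Q)] For each $m\in\Q$, the series $\sum_{(T,e)=m}a_T(x)q^T$, for $x\in X$, are the classical components of a holomorphic adelic Jacobi form $\eta_m$ of weight $\rho$ and index $m$ on $Q'(\A_f)X\times G(\R)$. In particular $\eta_m$ is left $Q'(\Q)$-invariant, is right $U$-invariant, and has moderate growth on $G(\R)$ for each fixed finite component.
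\end{itemize}
Let $M_\rho(U)$ be the space of holomorphic automorphic forms of weight $\rho$ and level $U$. Pollack \cite[Theorem 1.4]{Pol26} proves that $M_\rho(U)\to M^f_\rho(X,U)$ is an isomorphism when
\begin{equation}\label{eqn:pollack}
P(\Q)X=G(\A_f)=Q(\Q)X,\qquad Q'(\Q)X\subseteq N_P(\A_f)\,(P\cap Q')(\Q)X .
\end{equation}

For general $X$, define a \emph{path} from $x\in X$ to $x'\in X$ to be a sequence $\gamma_1,\dots,\gamma_k$ in $P(\Q)\cup Q'(\Q)$ such that $\gamma_j\cdots\gamma_1x\in X$ for all $j$ and $\gamma_k\cdots\gamma_1x\in x'U$. Its \emph{product} is $\gamma_k\cdots\gamma_1$. Being joined by a path is an equivalence relation on $X$; let $\Sigma$ be a set of representatives. The products of the paths from $x$ to itself form a subgroup $\Delta_x$ of $\Gamma_x=G(\Q)\cap xUx^{-1}$.

\begin{theorem}\label{thm:adelic}
Let $X$ be any nonempty subset of $G(\A_f)$ with $XU=X$. Then $\Delta_x$ has finite index in $\Gamma_x$ for every $x\in X$. For every $(a_T)_T\in M^f_\rho(X,U)$ the series $f_x=\sum_Ta_T(x)q^T$ converge, and $(a_T)_T\mapsto(f_x)_{x\in\Sigma}$ is an isomorphism
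\[
M^f_\rho(X,U)\simeq\prod_{x\in\Sigma}M_\rho(\Delta_x).
\]
Under the hypotheses \eqref{eqn:pollack} the right side is $M_\rho(U)$.
\end{theorem}

\begin{remark}\label{rmk:question}
In \cite[Remark 1.5]{Pol26} it is asked whether $M_\rho(U)\to M_\rho^f(X,U)$ remains an isomorphism when only $G(\A_f)=G(\Q)X$ is assumed, for instance when $G$ is simply connected and $X=U$. In that case Theorem \ref{thm:adelic} gives
\[
M^f_\rho(U,U)=M_\rho(\Delta),\qquad \Delta=\langle\Gamma\cap P,\ \Gamma\cap Q'\rangle,\qquad\Gamma=G(\Q)\cap U.
\]
So convergence and modularity always hold. The map need not be onto, however, because $\Delta$ can be smaller than $\Gamma$.

To see this, take $\Gamma=\Gamma(N)\subseteq\Sp_{2n}(\Z)$ with $n\geq 2$ and $N\geq3$. The map $\gamma\mapsto\gamma_{n+1,1}/N \bmod N$ is a surjective homomorphism $\Gamma\to\Z/N$. It is trivial on $\Gamma\cap P$ and on $\Gamma\cap Q$. Hence $\Delta\backslash D\to\Gamma\backslash D$ has degree at least $N$. Forms of suitable large scalar weight separate the points of $\Delta\backslash D$ \cite{BB}, so in such a weight $M_\rho(U)\subsetneq M^f_\rho(U,U)$.
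\end{remark}

\subsection{Related work}
The subject begins with Aoki \cite{Aoki} and Ibukiyama--Poor--Yuen \cite{IPY}. Bruinier and Raum \cite{BR15} treated $\Sp_{2n}(\Z)$, and Pollack \cite{Pol24} gave a different proof for cusp forms. Xia \cite{Xia} treated unitary groups over norm-Euclidean imaginary quadratic fields. Raum \cite{Raum} recently proved automatic convergence for $U(n,n)$ over every CM field and in every cogenus, using the symmetries from $\GL_n$ of the ring of integers.

For general arithmetic subgroups of $\Sp_{2n}$, Bruinier and Raum \cite{BR24} and Fan \cite{Fan} prove modularity by geometric methods. Like \cite{Pol26}, they start from compatible expansions at all cusps. The result closest in spirit to Theorem \ref{thm:main} is that of Aoki, Ibukiyama and Poor \cite{AIP}. They show that a scalar paramodular series in genus two, given at one cusp, converges if it satisfies a single involution condition. That condition makes the series of Jacobi type along two boundary curves, so its convergence is a case of Theorem \ref{thm:main}.

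Two ideas below come from these papers. The scheme of bounding coefficients inductively through a quantitative Sturm bound is Pollack's \cite{Pol24,Pol26}. Restricting Jacobi forms to the leaves $z=x\tau+y$, with $x,y$ rational, is central to \cite{AIP,Raum}. We use the generic leaves instead, together with an ergodicity argument.

\subsection{Proof idea}
Take $G=\Sp_4$, and suppose $f$ has Jacobi type along two independent vectors $v,v'$. Let $e^{B(M)}$ be the largest size, on a fixed compact set, of a Fourier--Jacobi coefficient of index at most $M$ in either expansion. Let $\phi$ be the coefficient of index $M$ along $v$. There is a small open set $\Omega\subseteq D$ on which the significant terms $a_T$ of $\phi$ all satisfy $T[v']\leq\theta M$, for a fixed $\theta<1$. These terms occur in the other expansion with smaller index. So on $\Omega$ the size of $\phi$ is controlled by $B(\theta M)$.

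The main point is that this local information suffices. The size of a Jacobi form of index $M$ on any open set controls its size on any compact set, up to a factor $e^{o(M)}$. Indeed, along a leaf $z=x\tau+y$ with $x,y$ real, the logarithm of the normalized absolute value of $\phi$ is subharmonic up to an error that depends on the weight but not on the index. Moreover almost every leaf meets $\Omega$, modulo the level. We obtain $B(M)\leq B(\theta M)+o(M)$. Hence $B(M)=o(M)$, and $f$ converges.

Because $\Omega$ may be chosen freely, we never have to move a point into a Siegel set. This avoids the obstacle described in \cite[Remark 1.5]{Pol26}.

\subsection{Outline of paper}
Section \ref{sec:boundary} recalls the structure of boundary components and proves the facts about Jacobi groups that we need. Section \ref{sec:cone} constructs the open sets $\Omega$. Section \ref{sec:smallness} proves the estimate for Jacobi forms. Section \ref{sec:autconv} proves the results stated above.

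\section{Boundary components and Jacobi groups}\label{sec:boundary}
In this section we collect the structure theory, and we show that the relevant arithmetic Jacobi groups generate a subgroup of finite index.

\subsection{Siegel domains}
We use the following facts from \cite[Chapter III, \S4]{AMRT}. Let $F$ be a proper rational boundary component.
\begin{itemize}
\item[(S1)] The cone $C_F$ is symmetric, that is, homogeneous and self-dual. There is a smooth map $Y_F:D_F\to Z_F$ with $Y_F(n(z)p)=Y_F(p)+\im z$ and $D=Y_F^{-1}(C_F)$.
\item[(S2)] If $F_0\leq F$, then $\overline{C}_F=\overline C_{F_0}\cap Z_F$, and this is a face of $\overline C_{F_0}$.
\item[(S3)] If $F_0<F$, then $H_F$ centralizes $Z_F$ and preserves $Y_F$. There is a point $o\in D$ whose stabilizer in $H_F$ is a maximal compact subgroup $K_F$ of $G_F$, such that $G_Fo$ is a complex submanifold isomorphic to $F$. The map $(v,g)\mapsto n(iv)go$ is a diffeomorphism $Z_F\times H_F/K_F\to D_F$.
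\end{itemize}

\subsection{Roots}
The roots of a maximal $\Q$-split torus $S$ in the Lie algebra $\g$ of $G$ form a system of type $C_s$ or $BC_s$ \cite[\S\S2--3]{BB}. They are $\pm e_a\pm e_b$, $\pm2e_a$, and possibly $\pm e_a$. Write a root as $\alpha=\sum_a\alpha_ae_a$.

A subset $I\subseteq\{1,\dots,s\}$ gives a cocharacter $\lambda_I=\sum_{a\in I}(2e_a)^\vee$. The parabolic subgroup attached to $\lambda_I$ is the normalizer of a rational boundary component $F=F(I)$, with $F(\emptyset)=D$ and
\[Z_{F}=\bigoplus_{\{a,b\}\subseteq I}\g_{e_a+e_b}\qquad(a=b\text{ allowed}).\]
If $I\neq\{1,\dots,s\}$, the Lie algebra of $G_F$ is generated by the $\g_\alpha$ with $\alpha_a=0$ for all $a\in I$. The Lie algebra $\h_F$ of $H_F$ is generated by the $\g_\alpha$ with $\alpha_a\geq0$ for all $a\in I$. We put $\h_D=\g$, which agrees with this description. Since $H_F$ is generated by rational unipotent subgroups, its arithmetic subgroups are Zariski dense in it.

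Suppose $F,F'\geq F_0$. The parabolic subgroups $Q_F\cap Q_{F_0}$ and $Q_{F'}\cap Q_{F_0}$ contain a common maximal split torus. So we may assume that $F_0=F(I_0)$, $F=F(I)$ and $F'=F(I')$ with $I,I'\subseteq I_0$. Then $Z_F\cap Z_{F'}=Z_{F(I\cap I')}$. In particular the component $F_*$ of Theorem \ref{thm:main} exists.

Every nonzero $x\in\g_\alpha(\Q)$ belongs to an $\mathfrak{sl}_2$-triple $(x,\alpha^\vee,y)$ with $y\in\g_{-\alpha}$. This is used in each of the next three proofs.

\subsection{Jacobi groups}
Let $F_0<F<D$, and let $\Lambda\subseteq H_F$ be arithmetic. The space $\X=\Lambda Z_F\backslash H_F$ carries an $H_F$-invariant probability measure.

\begin{lemma}\label{lem:ergodic}
Every nonempty open subset of $\X$ that is right $G_F$-invariant has full measure.
\end{lemma}
\begin{proof}
Write $F=F(I)$ and $V=N_F/Z_F$. We first show that $V^{G_F}=0$. This subspace is rational and $S$-stable. The weights of $V$ are $e_a\pm e_b$ and possibly $e_a$, where $a\in I$ and $b\notin I$. The weights $e_a\pm e_b$ do not occur in $V^{G_F}$, because they are nontrivial on the coroot $(2e_b)^\vee$ of $G_F$. Now let $0\neq x\in\g_{e_a}(\Q)$, and choose $b\notin I$. The map $(\ad x)^2$ is injective on $\g_{e_b-e_a}$. Hence $[x,\g_{e_b}]$ is a nonzero subspace of $\g_{e_a+e_b}\subseteq V$, and $x$ is not fixed by $G_F$. So $V^{G_F}=0$.

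The given open set corresponds to a $\Lambda$-invariant open subset of $H_F/Z_FG_F=V$. The group $\Lambda\cap N_F$ acts on $V$ through a lattice $V_\Z$, and $\Lambda$ acts on the torus $V/V_\Z$ by affine maps. The image of $\Lambda$ in $G_F$ is Zariski dense, and $G_F$ is connected and semisimple. Therefore every nontrivial character of the torus has an infinite $\Lambda$-orbit. The Fourier coefficients of the indicator function of our set are square-summable, and their absolute values are constant on orbits. Hence that function is constant almost everywhere.
\end{proof}

We will use the following theorem.

\begin{theorem}[Benoist--Miquel \cite{BM}]\label{thm:BM}
Let $\mathcal G$ be a semisimple real algebraic group of real rank at least two, and let $N$ be the unipotent radical of a proper parabolic subgroup. Let $\Delta\subseteq\mathcal G$ be discrete and Zariski dense. Suppose $\Delta$ contains a lattice of $N$ that meets every proper normal algebraic subgroup of $\mathcal G$ trivially. Then $\Delta$ is a lattice in $\mathcal G$.
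\end{theorem}

\begin{proposition}\label{prop:generate}
Suppose $F_0<F_j<D$ for $1\leq j\leq\ell$, and $\bigcap_jZ_{F_j}=0$. Let $\Gamma\subseteq G$ be arithmetic, and let $\Lambda_j\subseteq\Gamma$ be an arithmetic subgroup of $H_{F_j}$. Then $\Delta=\langle\Lambda_1,\dots,\Lambda_\ell\rangle$ has finite index in $\Gamma$.
\end{proposition}
\begin{proof}
We claim that $\h_{F(I)}$ and $\h_{F(I')}$ generate $\h_{F(I\cap I')}$. Let $\alpha$ be a root with $\alpha_a\geq0$ on $I\cap I'$. Then $\g_\alpha$ lies in one of the first two algebras, unless $\alpha=-e_a-e_b$ with $a\in I\setminus I'$ and $b\in I'\setminus I$. In that case
\[\g_\alpha=[\g_{-2e_a},\g_{e_a-e_b}],\qquad \g_{-2e_a}\subseteq\h_{F(I')},\qquad\g_{e_a-e_b}\subseteq\h_{F(I)}.\]
This proves the claim. By induction on $\ell$, the $\h_{F_j}$ generate $\g$. So $\Delta$ is Zariski dense.

The group $\Delta$ contains the lattice $\Lambda_1\cap N_{F_1}$ of $N_{F_1}$. Since $G$ is $\Q$-simple, a nontrivial rational unipotent element lies in no proper normal algebraic subgroup. By Theorem \ref{thm:BM}, $\Delta$ is a lattice, so it has finite index in $\Gamma$.
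\end{proof}

\begin{lemma}\label{lem:translates}
Let $F_0<F<D$, and let $\Gamma$ be arithmetic. There are $\gamma_1,\dots,\gamma_\ell\in\Gamma\cap Q_{F_0}$ with $\bigcap_jZ_{\gamma_jF}=0$.
\end{lemma}
\begin{proof}
The intersection of all $Z_{\gamma F}$, for $\gamma\in\Gamma\cap Q_{F_0}$, is attained by finitely many of them. So we may write it as $Z_{F(I)}$, where $F_0=F(I_0)$ and $I\subsetneq I_0$. Suppose $a\in I$, and choose $b\in I_0\setminus I$. There is a nonzero $x\in\g_{e_b-e_a}(\Q)$ with $\exp x\in\Gamma\cap Q_{F_0}$. Then $\exp x$ preserves $Z_{F(I)}$, and hence so does $\ad x$. But $0\neq[x,\g_{2e_a}]\subseteq\g_{e_a+e_b}$, a contradiction. Thus $I=\emptyset$.
\end{proof}

\section{The cone}\label{sec:cone}
In this section we prove the convexity statements that take the place of reduction theory. Fix $F_0,F_1,\dots,F_\ell$ and $F_*$ as in Theorem \ref{thm:main}. Abbreviate $Z_j=Z_{F_j}$ and $Y_j=Y_{F_j}$ for $j\geq1$, and $Y=Y_{F_0}$. For $x,x'\in J$, write $x\leq x'$ if $x'-x\in\overline C$.

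\begin{lemma}\label{lem:schur}
For $p\in D$ we have $0\leq Y_j(p)\leq Y(p)$. If $p,p'\in D$ and $Y(p')=tY(p)$ with $t>0$, then $Y_j(p')=tY_j(p)$.
\end{lemma}
\begin{proof}
By (S1), for $v\in Z_j$ we have
\[
Y(p)-v\in C\iff n(-iv)p\in D\iff Y_j(p)-v\in C_{F_j}.
\]
Letting $v$ tend to $Y_j(p)$ gives $Y_j(p)\leq Y(p)$, and $Y_j(p)\geq0$ by (S1) and (S2). The equivalence also shows that $Y_j(p)$ is the vertex of the cone $\{v\in Z_j:Y(p)-v\in C\}$. This gives the second assertion.
\end{proof}

For $\Sp_{2n}$, the matrix $Y_j(p)$ is a Schur complement in $Y(p)$.

Fix a point $1\in C$. Then $J$ is a Euclidean Jordan algebra with unit $1$, and $\overline C$ is its cone of squares. We recall some standard facts; see \cite[Chapters III--IV]{FK} and \cite[Chapter II]{AMRT}. For an idempotent $c$, the space $J(c)=\{x:cx=x\}$ is a Euclidean Jordan algebra with unit $c$ and closed cone $\overline C\cap J(c)$. These cones are exactly the faces of $\overline C$. The orthogonal projection onto $J(c)$ preserves $\overline C$ and sends $1$ to $c$. If $J(c')\subseteq J(c)$, then $c-c'$ is an idempotent with $J(c')\cap J(c-c')=0$. In that case an element of $\overline C\cap J(c)$ is orthogonal to $c-c'$ if and only if it lies in $J(c')$.

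Define idempotents $c_j$, $c_{jk}$ and $c_*$ by
\[
J(c_j)=Z_j,\qquad J(c_{jk})=Z_j\cap Z_k,\qquad J(c_*)=Z_{F_*}.
\]

\begin{lemma}\label{lem:gap}
There is $\kappa\in(0,1)$ with the following property. For every $j$, and every $m\in Z_j^\vee$ that is nonnegative on $C_{F_j}$, there is $k$ with
\[m(c_{jk})\leq(1-\kappa)m(c_j)+m(c_*).\]
\end{lemma}
\begin{proof}
Put $d_k=c_j-c_{jk}$ and $d=\sum_kd_k$. Since $0\leq d_k\leq c_j-c_*$, we have $d\in\overline C\cap J(c_j-c_*)$. Suppose $x\in\overline C\cap J(c_j-c_*)$ is orthogonal to $d$. Then it is orthogonal to each $d_k$. So $x$ lies in $\bigcap_kJ(c_{jk})=J(c_*)$, and $x=0$. By self-duality, $d$ is interior to the cone of $J(c_j-c_*)$. Hence $d\geq\ell\kappa(c_j-c_*)$ for all small $\kappa>0$. It follows that $m(d_k)\geq\kappa\, m(c_j-c_*)$ for some $k$, which implies the lemma.
\end{proof}

\begin{lemma}\label{lem:region}
For all $j,k$ and $\delta>0$ there is a nonempty, relatively compact open set $\Omega_{jk}\subseteq D$ on which
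\[Y(p)\geq c_k\qquad\text{and}\qquad Y_j(p)\leq c_{jk}+\delta c_j.\]
\end{lemma}
\begin{proof}
For $t>0$ choose $p_t\in D$ with $Y(p_t)=c_k+t1$. By Lemma \ref{lem:schur}, $Y_j(p_t)$ stays bounded as $t\to0$, and every limit point $u\in Z_j$ satisfies $0\leq u\leq c_k$. Since $\overline C\cap Z_k$ is a face, $u\in Z_j\cap Z_k$. Projecting the inequality $u\leq1$ to $J(c_{jk})$ gives $u\leq c_{jk}$. So for small $t$ we have $c_{jk}+\delta c_j-Y_j(p_t)\in C_{F_j}$, and also $Y(p_t)-c_k\in C$. Both conditions are open, so they hold near $p_t$.
\end{proof}

\section{Propagation of smallness}\label{sec:smallness}
In this section we prove a quantitative Sturm bound in which an arbitrary open set plays the role of the first Fourier coefficients. Fix $F_0<F<D$, a weight $\E$, a level $\Lambda\subseteq H_F$, and a norm $|\cdot|$ on $Z_F^\vee$. For a holomorphic section $\phi$ over $D_F$ of index $m$, define the normalized absolute value
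\[
|\phi|(p)=\|\phi(p)\|\,e^{2\pi m(Y_F(p))}\qquad(p\in D).
\]

\begin{theorem}\label{thm:smallness}
Let $\K\subseteq D$ be compact, let $\Omega\subseteq D$ be open and nonempty, and let $\eps>0$. There is a constant $b>0$ such that, for every $m$ and every Jacobi form $\phi$ of weight $\E$, level $\Lambda$ and index $m$,
\[
\sup_\K|\phi|\leq b\,e^{\eps|m|}\sup_\Omega|\phi|.
\]
\end{theorem}

Throughout this section, constants are independent of $\phi$ and $m$. Let $o$ be as in (S3). We have $|\phi|(n(iv)go)=\|n(iv)\phi(go)\|\,e^{2\pi m(Y_F(o))}$, and $n(iv)$ commutes with $H_F$. Hence
\begin{equation}\label{eqn:compare}
|\phi|(n(iv)go)\asymp|\phi|(go)
\end{equation}
uniformly for $g\in H_F$ and for $v$ in a compact subset of $C_F-Y_F(o)$. Define a continuous function on $H_F$ by
\[h_\phi(g)=\log^+|\phi|(go),\]
where $\log^+=\max(\log,0)$. We need two mean value inequalities. The error in the first does not depend on the index.

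\begin{lemma}\label{lem:mean}
There exist
\begin{itemize}
\item a probability measure $\mu$ on $G_F$, invariant under inversion, whose density is continuous, compactly supported and positive at $1$;
\item probability measures $\tau_r$ on $H_F$, for $0<r\leq1$, each with bounded density, all supported in one compact set $O$;
\item a constant $b_1>0$,
\end{itemize}
such that for every holomorphic $\phi$ of index $m$ and every $x\in H_F$,
\begin{align}
h_\phi(x)&\leq\int h_\phi(xg)\,d\mu(g)+b_1,\label{eqn:leaf}\\
h_\phi(x)&\leq\int h_\phi(xg)\,d\tau_r(g)+b_1(1+r|m|).\label{eqn:ball}
\end{align}
\end{lemma}
\begin{proof}
The translate $x^{-1}\phi$ also has index $m$, and $h_{x^{-1}\phi}(g)=h_\phi(xg)$. So we may assume $x=1$. Choose holomorphic coordinates centered at $o$, and trivialize $\E$ near the closed unit ball $\mathbb B\subseteq D$. Let $|\cdot|_0$ be the Euclidean norm in this trivialization. The function
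\[w=\log^+\bigl(e^{2\pi m(Y_F(o))}|\phi|_0\bigr)\]
is plurisubharmonic on $\mathbb B$. By \eqref{eqn:compare}, if $p=n(iv)go\in\mathbb B$, then
\begin{equation}\label{eqn:wh}
w(p)=h_\phi(g)+O(1+|m(v)|).
\end{equation}

Take $\mu$ to be bi-$K_F$-invariant, with small support. In the Harish-Chandra realization of $G_Fo$ centered at $o$, the group $K_F$ contains the rotations by scalars of modulus one. So the image of $\mu$ in $G_Fo$ is rotation invariant, and $w(o)\leq\int w(go)\,d\mu(g)$. On $G_Fo$ we have $v=0$, so \eqref{eqn:wh} gives \eqref{eqn:leaf}.

Next, $w(o)$ is at most the Lebesgue average of $w$ over the ball of radius $r$, and on that ball $v=O(r)$. Push this average forward by the projection $D_F\to H_F/K_F$ given by (S3). Let $\tau_r$ be its right $K_F$-invariant lift to $H_F$. Then \eqref{eqn:wh} gives \eqref{eqn:ball}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smallness}]
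For a Jacobi form $\phi$, the function $h=h_\phi$ descends to $\X=\Lambda Z_F\backslash H_F$. It is integrable, because $h(g)\ll_\phi1+\log^+\|g\|$ by moderate growth, and this bound is integrable over Siegel sets. We need no uniformity in this statement.

By \eqref{eqn:compare} and (S3), and after scaling $\phi$, it suffices to prove the following. Let $\K\subseteq\X$ be compact and let $\Omega\subseteq\X$ be open and nonempty. If $h=0$ on $\Omega$, then $\sup_\K h\leq\eps|m|+O(1)$.

\emph{Step 1: averaging along the leaves.} Put $\Av u(x)=\int u(xg)\,d\mu(g)$. The operator $\Av$ is positive and symmetric, and it preserves integrals over $\X$. By \eqref{eqn:leaf}, for each $l\geq1$ the function $\Av^lh+lb_1-h$ is nonnegative. Its integral over $\X$ is $lb_1$. Integrating it over a measurable set $W\subseteq\X$ therefore gives
\begin{equation}\label{eqn:harnack}
\int_\X h\cdot\Av^l\mathbf 1_W=\int_W\Av^lh\leq\int_Wh+lb_1.
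\end{equation}

\emph{Step 2: a doubling inequality.} By \eqref{eqn:ball}, for every compact $\K'\subseteq\X$ and $0<r\leq1$ there is a constant $b(\K',r)$ with
\begin{equation}\label{eqn:sup}
\sup_{\K'}h\leq b(\K',r)\int_{\K'O}h+b_1(1+r|m|).
\end{equation}
Choose a compact set $N_0\subseteq N_F$ with $(\Lambda\cap N_F)N_0=N_F$, and a compact neighborhood $O_0$ of $1$ in $G_F$. Enlarge $\K$ so that it contains the image of $N_0O_0$.

Any compact subset of $\X$ lies in the image of $N_0O_1$ for some compact $O_1\subseteq G_F$. For $u\in N_0$ and $g\in O_1$ we have $\Av^l\mathbf 1_\K(ug)\geq\mu^{*l}(g^{-1}O_0)$. Since $G_F$ is connected, for large $l$ the right side has a positive lower bound on $O_1$. So \eqref{eqn:harnack} with $W=\K$ shows that the integral of $h$ over any fixed compact set is $O(1+L)$, where $L=\sup_\K h$. Now \eqref{eqn:sup}, with $\K'=\K O$ and $r=1$, gives a constant $b_2$ with
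\begin{equation}\label{eqn:doubling}
\sup_{\K O}h\leq b_2(1+|m|+L).
\end{equation}

\emph{Step 3: ergodicity.} If $x\in\Omega G_F$, then $\Av^l\mathbf 1_\Omega(x)>0$ for large $l$. By Lemma \ref{lem:ergodic}, $\sum_{l\geq1}\Av^l\mathbf 1_\Omega$ is positive almost everywhere. So for each $\eta>0$ there is an integer $l_0$ such that
\[\sum_{l=1}^{l_0}\Av^l\mathbf 1_\Omega\geq1/l_0\]
outside a set of measure at most $\eta$. Neither $l_0$ nor this exceptional set depends on $\phi$. Since $h=0$ on $\Omega$, inequality \eqref{eqn:harnack} with $W=\Omega$ shows that the integral of $h$ over the complement of the exceptional set is at most $l_0^3b_1$. On the exceptional part of $\K O$ we use \eqref{eqn:doubling}. Inserting these bounds in \eqref{eqn:sup}, we obtain
\[
L\leq b(\K,r)\bigl(l_0^3b_1+\eta b_2(1+|m|+L)\bigr)+b_1(1+r|m|).
\]
First choose $r$ with $b_1r\leq\eps/4$. Then choose $\eta$ with $b(\K,r)\eta b_2\leq\min(1/2,\eps/4)$. This gives $L\leq\eps|m|+O(1)$, as required.
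\end{proof}

\section{Automatic convergence}\label{sec:autconv}
We can now prove the results of the introduction. We keep the notation of Section \ref{sec:cone}.

\subsection{The convergence criterion}
\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Fix $m_*\in Z_{F_*}^\vee$. Passing from $f$ to $f_{F_*,m_*}$ keeps or discards each $f_{F_j,m}$ as a whole. So we may assume that $T|_{Z_{F_*}}=m_*$ for all $T$ that occur, and we must prove that $f$ converges.

Write $\phi_{j,m}$ for the Jacobi form $f_{F_j,m}$. Fix a nonempty, relatively compact open set $\Omega_0\subseteq D$, and put
\[
\beta_j(m)=\sup_{\Omega_0}|\phi_{j,m}|,\qquad B(M)=\max\{\log^+\beta_j(m):1\leq j\leq\ell,\ m(c_j)\leq M\}.
\]
The indices $m$ with $\phi_{j,m}\neq0$ lie in a lattice and are nonnegative on $C_{F_j}$, and $c_j\in C_{F_j}$. Hence $|m|\asymp m(c_j)$ for these $m$, and only finitely many of them have $m(c_j)\leq M$. In particular $B(M)$ is finite.

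\begin{claim}\label{claim:coeff}
Let $\K\subseteq D$ be compact, $\eps>0$ and $0<t\leq1$. Uniformly in $T$ and $p\in\K$,
\begin{equation}\label{eqn:coeff}
\|a_T(p)\|\,e^{2\pi T(Y_j(p))}\ll e^{\eps T(c_j)}\,\beta_j(T|_{Z_j})\,e^{-2\pi(1-t)T(Y(p)-Y_j(p))}.
\end{equation}
\end{claim}
\begin{proof}
Let $m=T|_{Z_j}$. By Fourier inversion, $a_T(p)$ is the average of $e^{-2\pi iT(u)}n(-u)\phi_{j,m}(n(u)p)$ over $u$ in a fixed compact torus quotient of $J$. By Lemma \ref{lem:schur}, $Y_j(n(u)p)=Y_j(p)$. So the left side of \eqref{eqn:coeff} is at most the supremum of $|\phi_{j,m}|$ over a fixed compact set. The case $t=1$ now follows from Theorem \ref{thm:smallness}.

For general $t$, put $p'=n(-i(1-t)Y(p))p$. Then $Y(p')=tY(p)$, so $p'$ stays in a compact subset of $D$, and $Y_j(p')=tY_j(p)$. Since $a_T$ has index $T$,
\[\|a_T(p)\|\ll e^{-2\pi(1-t)T(Y(p))}\|a_T(p')\|.\]
Applying the case $t=1$ at $p'$ gives \eqref{eqn:coeff}.
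\end{proof}

Since $Y_j(p)\geq0$, the claim implies
\begin{equation}\label{eqn:coeff2}
\|a_T(p)\|\ll\exp\bigl(\eps T(c_j)+B(T(c_j))-2\pi(1-t)T(Y(p))\bigr).
\end{equation}

\begin{claim}\label{claim:growth}
One has $B(M)=o(M)$ as $M\to\infty$.
\end{claim}
\begin{proof}
Let $\kappa$ be as in Lemma \ref{lem:gap}. Put $\delta=\kappa/4$ and $\theta=1-\delta$, and take the sets $\Omega_{jk}$ of Lemma \ref{lem:region} for this $\delta$. Fix $0<\eps<\delta/2$. Implied constants may depend on $\eps$, but not on $m$ or $p$.

Consider a nonzero $\phi_{j,m}$ with $M=m(c_j)$ so large that $m_*(c_*)\leq\delta M$. Choose $k$ by Lemma \ref{lem:gap}, and let $p\in\Omega_{jk}$. Then
\begin{equation}\label{eqn:small}
m(Y_j(p))\leq m(c_{jk})+\delta M\leq(1-2\delta)M.
\end{equation}
For $T$ with $T|_{Z_j}=m$, put $E_T=T(Y(p)-Y_j(p))\geq0$. We split the sum
\[
|\phi_{j,m}|(p)\leq\sum_{T|_{Z_j}=m}\|a_T(p)\|\,e^{2\pi T(Y_j(p))}
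\]
according to the size of $E_T$.

Suppose first that $E_T<\delta M$. By \eqref{eqn:small} and Lemma \ref{lem:region},
\[T(c_k)\leq T(Y(p))\leq\theta M.\]
Since $Y(p)$ stays in a compact subset of $C$, there are $O(M^{\dim J})$ such $T$. Apply \eqref{eqn:coeff2} with $k$ in place of $j$ and with $t=\eps$, and use $T(Y_j(p))\leq T(Y(p))\leq M$. Each term is then $\ll e^{(1+2\pi)\eps M+B(\theta M)}$. So these terms contribute $\ll e^{8\eps M+B(\theta M)}$.

Suppose next that $E_T\geq\delta M$. Then $T(Y(p))\leq E_T+M\leq2E_T/\delta$, and so
\[\pi E_T\geq E_T+2E_T\geq\delta M+\delta T(Y(p)).\]
By \eqref{eqn:coeff} with $t=1/2$, these terms contribute
\[
\ll e^{(\eps-\delta)M}\beta_j(m)\sum_Te^{-\delta T(Y(p))}\ll e^{(\eps-\delta)M}\beta_j(m).
\]

Now apply Theorem \ref{thm:smallness} to the closure of $\Omega_0$ and the open set $\Omega_{jk}$. We get
\[
\beta_j(m)\ll e^{\eps M}\sup_{\Omega_{jk}}|\phi_{j,m}|\ll e^{9\eps M+B(\theta M)}+e^{(2\eps-\delta)M}\beta_j(m).
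\]
Since $2\eps<\delta$, for large $M$ the last term can be absorbed into the left side. Only finitely many pairs $(j,m)$ have been excluded, and $B$ is nondecreasing. Hence
\[
B(M)\leq B(\theta M)+9\eps M+O_\eps(1)\qquad\text{for all }M\geq0.
\]
Iterating $O(\log M)$ times gives $B(M)\leq9\eps M/\delta+O_\eps(\log M)$ for $M\geq2$. As $\eps$ can be taken arbitrarily small, the claim follows.
\end{proof}

On a compact subset of $D$ we have $T(c_1)\ll T(Y(p))$. So \eqref{eqn:coeff2} with $j=1$, $t=1/2$ and $\eps$ small, together with Claim \ref{claim:growth}, gives $\|a_T(p)\|\ll e^{-T(Y(p))}$ there. Thus $f$ converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By part (1), $f$ converges to a holomorphic section over $D$. For each $j$ it equals $\sum_m\phi_{j,m}$, so it is $\Lambda_j$-invariant. Now apply Proposition \ref{prop:generate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
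Write $F_0=F(I_0)$ and $F_*=F(I)$, with $\emptyset\neq I\subsetneq I_0$, and put $\lambda=\lambda_I$. Choose a faithful rational representation of $G$ and a basis of eigenvectors for $\lambda$. Let $\Gamma$ be the stabilizer in $G(\Q)\cap G(\R)^0$ of the lattice spanned by this basis, and let $\Lambda=\Gamma\cap H_{F_*}$. Elements of $\Lambda$ are block triangular, and $\lambda(k)\Lambda\lambda(k)^{-1}\subseteq\Lambda$ for all integers $k\geq1$.

Take a nonzero cusp form for $\Gamma$, whose weight is a high power of the canonical bundle. Let $\phi$ be one of its nonzero Fourier--Jacobi coefficients along $F_*$. Its index $m$ is nonzero, and $\|\phi\|$ is bounded on $D$. Each translate $\phi_k=\lambda(k)^{-1}\phi$ is bounded and $\Lambda$-invariant, and has index $k^2m$.

The group $\Lambda$ contains a lattice in $J$. So the Fourier expansions of the $\phi_k$ at $F_0$ are supported on the elements $T\geq0$ of one lattice, and their supports are disjoint. For any constants $b_k$, the sum $f=\sum_kb_k\phi_k$ is therefore a formal series at $F_0$. Each nonzero $f_{F_j,m'}$ is a Fourier--Jacobi coefficient of a single $b_k\phi_k$. It is thus bounded and invariant under $\Lambda\cap H_{F_j}=\Gamma\cap H_{F_j}$. Hence $f$ has Jacobi type along every $F_j$. If the $b_k$ grow fast enough, $f$ diverges.
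\end{proof}

\subsection{A single cusp}
\begin{proof}[Proof of Corollary \ref{cor:onecusp}]
Choose $\gamma_1,\dots,\gamma_\ell$ by Lemma \ref{lem:translates}. The group $\Delta$ contains each $\gamma_j(\Gamma\cap H_F)\gamma_j^{-1}$, so it has finite index by Proposition \ref{prop:generate}. If $f$ is as in the statement, then $f=\gamma_jf$ has Jacobi type along $\gamma_jF$ for each $j$. By Theorem \ref{thm:main}, $f$ converges. Its sum is invariant under both $\Gamma\cap Q_{F_0}$ and $\Gamma\cap H_F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adelic}]
The group $\Delta_x$ contains $\Gamma_x\cap P$ and $\Gamma_x\cap Q'\supseteq\Gamma_x\cap H_F$. So it has finite index in $\Gamma_x$ by Corollary \ref{cor:onecusp}.

Let $(a_T)_T\in M^f_\rho(X,U)$ and $x\in X$. Condition (P), for $n(v)\in xUx^{-1}$, shows that the $T$ with $a_T(x)\neq0$ lie in a lattice. Thus $f_x$ is a formal series at $F_0$. For rational $v$, condition (P) says that
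\begin{equation}\label{eqn:edge}
f_{\gamma x}=\gamma f_x\qquad\text{whenever }x,\gamma x\in X
\end{equation}
for $\gamma\in P(\Q)$. In particular $f_x$ is invariant under $\Gamma_x\cap P$. By (Q), it has Jacobi type along $F$, of level $\Gamma_x\cap H_F$. So $f_x$ converges by Corollary \ref{cor:onecusp}. Summing the $Q'(\Q)$-invariance of $\eta_m$ over $m$ gives \eqref{eqn:edge} for $\gamma\in Q'(\Q)$ as well. Hence $f_{x'}=\gamma f_x$ whenever $\gamma$ is the product of a path from $x$ to $x'$. It follows that $f_x\in M_\rho(\Delta_x)$ and that the map in the theorem is injective.

Conversely, suppose we are given $f_x\in M_\rho(\Delta_x)$ for $x\in\Sigma$. For $x'\in X$, set $f_{x'}=\gamma f_x$, where $\gamma$ is the product of a path from some $x\in\Sigma$ to $x'$. This does not depend on the path, and \eqref{eqn:edge} holds for $\gamma\in P(\Q)\cup Q'(\Q)$. By the Koecher principle, $f_{x'}$ has moderate growth and an expansion $\sum_{T\geq0}a_T(x')q^T$. Condition (P) holds for rational $v$. It then holds for all $v$, because both sides are locally constant in $v$ and $J(\Q)$ is dense in $J(\A_f)$.

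To verify (Q), define the classical component of $\eta_m$ at $\gamma x'$, for $\gamma\in Q'(\Q)$ and $x'\in X$, to be the $m$th Fourier--Jacobi coefficient of $\gamma f_{x'}$. This is well defined by \eqref{eqn:edge}. Extend $\eta_m$ by zero to the rest of $Q'(\A_f)X$. The result is holomorphic, of moderate growth, left $Q'(\Q)$-invariant and right $U$-invariant. It satisfies $\eta_m(n(ze)g)=\psi(mz)\eta_m(g)$ for $z\in\Q+\R$, and hence for all $z\in\A$ by density. This proves surjectivity.

Finally, assume \eqref{eqn:pollack}, and put $R=P\cap Q$ and $R'=P\cap Q'$. Strong approximation for $N_P\subseteq R'$ gives $Q'(\Q)X\subseteq R'(\Q)X$. Since $Q(\Q)=R(\Q)Q'(\Q)$, it follows that $G(\A_f)=R(\Q)X$.

Suppose $\gamma\in G(\Q)$ and $x,\gamma x\in X$. Write $\gamma$ as a word in $P(\Q)$ and $Q(\Q)$. By inserting elements of $R(\Q)$, we may assume that all the intermediate points lie in $X$. Consider a letter $q\in Q(\Q)$ carrying $y\in X$ into $X$. Write $q=tq'$ with $t\in R(\Q)$ and $q'\in Q'(\Q)$, and write $q'y=ry'$ with $r\in R'(\Q)$ and $y'\in X$. Then $r^{-1}q',\,tr$ is a path from $y$ with product $q$. So $\gamma$ is the product of a path from $x$. Therefore $\Delta_x=\Gamma_x$, and $\Sigma$ is a set of representatives for $G(\Q)\backslash G(\A_f)/U$. Thus $\prod_{x\in\Sigma}M_\rho(\Delta_x)=M_\rho(U)$.
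\end{proof}

\end{document}
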